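\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{a4wide,enumerate,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{Small Triangulations of Real Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct triangulations of $\RP^d$ with at most $\exp(C\sqrt d)$ vertices. This removes a factor $\sqrt{\log d}$ from the exponent of the best previous construction. It matches the lower bound of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski, so the least number of vertices of a triangulation of $\RP^d$ is $\exp(\Theta(\sqrt d))$. We prove the same upper bound for all spherical space forms, with a constant that depends only on the fundamental group.
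\end{abstract}

\keywords{Triangulations, real projective space, discrete systolic geometry, doubling}

\subjclass[2020]{57Q15, 52B05, 53C23}

\maketitle

\section{Introduction}

We study how economically a closed manifold can be triangulated, using the following measure of size.

\begin{Definition}
A \emph{triangulation} of a closed manifold $M$ is a finite simplicial complex homeomorphic to $M$. The \emph{vertex number} $\mu(M)$ is the least number of vertices of a triangulation of $M$.
\end{Definition}

Real projective spaces are a classical test case. Arnoux and Marin \cite{AM91} proved a lower bound for $\mu(\RP^d)$ that is quadratic in $d$, while K\"uhnel \cite{Ku87} found a triangulation with $2^{d+1}-1$ vertices. All known upper bounds were exponential until Adiprasito, Avvakumov and Karasev \cite{AAK22} obtained $\exp(O(\sqrt d\log d))$. Their estimate was improved in \cite{FPP22}:

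\begin{Theorem}[Frankl, Pach, P\'alv\"olgyi]\label{thm:fpp}
There is a constant $C>0$ such that $\mu(\RP^d)\leq\exp(C\sqrt{d\log d})$ for all $d\geq2$.\qed
\end{Theorem}

A superpolynomial lower bound was found only recently \cite[Corollary 2]{FHMNV26}:

\begin{Theorem}[Frick, Hosseini, Myzelev, Narnapatti, Vasileuski]\label{thm:lower}
There is a constant $c>0$ such that $\mu(\RP^d)\geq\exp(c\sqrt d)$ for all sufficiently large $d$.\qed
\end{Theorem}

As its authors point out, this determines the power of $d$ in the exponent but leaves a factor $\sqrt{\log d}$ between the two bounds for $\log\mu(\RP^d)$. We close this gap by showing that the lower bound has the correct order. Before stating the results we explain how the problem is related to systoles and doubles.

\subsection{Systoles and doubles}

A triangulation of $\RP^d$ lifts to an antipodally symmetric triangulation of $S^d$ in which every edge path between antipodal vertices has length at least $3$. Conversely, every such triangulation of $S^d$ descends to $\RP^d$. Theorem \ref{thm:lower} is therefore a discrete relative of Gromov's systolic inequality \cite{Gro83}, and our task is to build a small space without short noncontractible loops.

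R\"ade \cite[Section 3]{Ra22} compares the geometry of a band with the systole of its double. His argument rests on two facts. Doubling increases the volume of a ball by a factor of at most $2$, and short loops in the double can be understood by folding them back into the band.

Similar facts hold for the orthant $\R^I_{\geq0}$, doubled in all of its walls at once. A point with $s$ nonzero coordinates lies on all but $s$ walls, so it has only $2^s$ copies in the double. The folding map $x\mapsto(|x_i|)_{i\in I}$ turns the absence of short loops into an intersection property of supports (Proposition \ref{prop:double}).

The remaining problem is combinatorial. Arrange the coordinates in about $k=\sqrt d$ rows. The construction in \cite{AAK22} is built from sets that consist, roughly speaking, of one row and one entry from every other row. Two such sets meet, because the transversal part of one hits the row of the other. However, there are $\exp(\Theta(k\log k))$ transversals, and this is the source of the logarithm.

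We allow only $\exp(O(k))$ transversals. In exchange we enlarge the row by $O(k)$ further entries. These are chosen so that an optimal transversal which misses the nonzero part of the row has to pass through one of them (Proposition \ref{prop:meet}). This is the main new step.

\subsection{Main results}

\begin{Theorem}\label{thm:main}
There is a constant $C>0$ such that, for every $d\geq1$, the space $\RP^d$ has a triangulation with at most $\exp(C\sqrt d)$ vertices.
\end{Theorem}

For large $d$ our triangulation is the antipodal quotient of a triangulated boundary of a convex polytope. In particular it is piecewise linear. Together with Theorem \ref{thm:lower} we obtain:

\begin{Corollary}
We have $\log\mu(\RP^d)=\Theta(\sqrt d)$ as $d\to\infty$.\qed
\end{Corollary}

In Section 4 we replace the two signs of a coordinate by a finite set of directions in a representation. This extends the result to lens spaces and, more generally, to all spherical space forms.

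\begin{Theorem}\label{thm:forms}
For every finite group $\Gamma$ there is a constant $C_\Gamma>0$ such that the following holds. If $\Gamma$ acts freely and orthogonally on $S^d$, $d\geq1$, then
$$\mu(S^d/\Gamma)\leq\exp(C_\Gamma\sqrt d).$$
If $\Gamma$ has even order and $d$ is sufficiently large, then also $\mu(S^d/\Gamma)\geq\frac{2}{\#\Gamma}\exp(c\sqrt d)$, with $c$ as in Theorem \ref{thm:lower}.
\end{Theorem}

Several ingredients come from earlier work. The use of a centrally symmetric polytope and the pattern of rows and transversals are taken from \cite{AAK22}. Arranging the entries of an error-correcting code in a square array is familiar from Ambainis' protocol for testing equality \cite{Am96}. The set systems in Lemma \ref{lem:disp} are dispersers, obtained by the usual random construction (compare \cite{Si88}). Generating many labels from one by moving along such graphs at every level of a tree is the idea behind the pseudorandom generator of Impagliazzo, Nisan and Wigderson \cite{INW94}.

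\section{Doubles and labellings}

Throughout, $[n]=\{1,\ldots,n\}$, the cardinality of a set $A$ is $\#A$, and $\one_A$ is its indicator vector. The unit sphere of a Euclidean space $L$ is denoted by $S(L)$.

\subsection{Quotients of polytopes}

We call two vertices of a convex polytope, not necessarily distinct, \emph{neighbours} if they lie in a common proper face. The following lemma is standard.

\begin{Lemma}\label{lem:quot}
Let a finite group $\Gamma$ act orthogonally on a Euclidean space $L$ and freely on $S(L)$. Let $P\subset L$ be a $\Gamma$-invariant polytope with $N$ vertices and with $0$ in its interior. Assume that, for every vertex $q$ and every $\gamma\neq1$, no vertex is a neighbour of both $q$ and $\gamma q$. Then $S(L)/\Gamma$ has a triangulation with $N/\#\Gamma$ vertices.
\end{Lemma}

\begin{proof}
Since $q$ is a neighbour of itself, a proper face contains at most one vertex from each orbit. Order the orbits of vertices. This orders the vertices of every proper face, compatibly with inclusions and with the action of $\Gamma$. Triangulate the proper faces in order of increasing dimension, by coning from the first vertex of a face over those of its facets which do not contain that vertex. The result is a $\Gamma$-invariant triangulation $T$ of $\partial P$ without new vertices.

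The vertices of a simplex of $T$ lie in distinct orbits. Suppose that two simplices $\tau,\tau'$ determine the same set of orbits. After translating $\tau'$ we may assume that they share a vertex $p$. If $q$ is a vertex of $\tau$ and $\gamma q$ is the corresponding vertex of $\tau'$, then both are neighbours of $p$, so $\gamma=1$. Hence $\tau=\tau'$.

It follows that the orbits of simplices form a simplicial complex on the set of orbits of vertices, and that this complex is homeomorphic to $\partial P/\Gamma$. Radial projection identifies $\partial P/\Gamma$ with $S(L)/\Gamma$.
\end{proof}

\subsection{The iterated double}

Let $I$ be a finite set. For $x\in\R^I$ we write $|x|=(|x_i|)_{i\in I}$ for its image under the \emph{folding map} $\R^I\to\R^I_{\geq0}$.

\begin{Definition}
The \emph{double} of a finite set $\U\subset\R^I_{\geq0}$ is
$$D\U=\{w\in\R^I:|w|\in\U\}.$$
It arises from $\U$ by reflecting successively in all coordinate hyperplanes, and it has $\sum_{u\in\U}2^{\#\supp u}$ elements.
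\end{Definition}

We say that $u\in\U$ is \emph{maximal at} $t\in\R^I_{\geq0}$ if $\la u,t\ra\geq\la u',t\ra$ for all $u'\in\U$.

\begin{Definition}\label{def:int}
Let $K\subset\R^I_{\geq0}\setminus\{0\}$. A nonempty finite set $\U\subset\R^I_{\geq0}$ is called \emph{intersecting over} $K$ if the following holds for all $t\in K$:
\begin{enumerate}[(i)]
\item If $u$ is maximal at $t$, then $\supp u\subset\supp t$.
\item If $u$ and $u'$ are maximal at $t$, possibly with $u=u'$, then $\supp u\cap\supp u'\neq\emptyset$.
\end{enumerate}
\end{Definition}

In this situation $\max_{u\in\U}\la u,t\ra>0$ for every $t\in K$.

\begin{Proposition}\label{prop:double}
Let $L\subset\R^I$ be a linear subspace of dimension $d+1$. If $\U$ is intersecting over $\{|x|:x\in S(L)\}$, then
$$\mu(\RP^d)\leq\frac12\sum_{u\in\U}2^{\#\supp u}.$$
\end{Proposition}

\begin{proof}
Let $\pi:\R^I\to L$ be the orthogonal projection and let $P=-P$ be the convex hull of $\pi(D\U)$. For $x\in S(L)$ and $w\in D\U$ we have
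$$\la\pi w,x\ra=\la w,x\ra\leq\la|w|,|x|\ra,$$
with equality if and only if $w_ix_i\geq0$ for all $i$. Hence the maximum of $\la\cdot,x\ra$ on $P$ equals $\max_{u\in\U}\la u,|x|\ra$, which is positive. Thus $0$ is an interior point of $P$.

For every vertex $p$ of $P$ choose $w(p)\in D\U$ with $\pi w(p)=p$, in such a way that $w(-p)=-w(p)$. Let $p$ and $q$ be neighbours. Then both maximize $\la\cdot,x\ra$ on $P$ for some $x\in S(L)$. By the above, $|w(p)|$ and $|w(q)|$ are maximal at $|x|$. By (i), every nonzero coordinate of $w(p)$ or $w(q)$ has the same sign as the corresponding coordinate of $x$. By (ii), the two supports meet. Therefore
$$\la w(p),w(q)\ra>0.$$
This inequality cannot hold for both $q$ and $-q$. So Lemma \ref{lem:quot} applies with $\Gamma=\{\pm1\}$.
\end{proof}

\subsection{Dense vectors}

We now fix the parameters of the construction. Let $d$ be large, let $r$ be the least integer with $4^r\geq\log_2d$, and let $k$ be the least positive multiple of $4^r$ with $k^2\geq d+1$. Put $m=2k$. Since $4^r<4\log_2d$, we have $3^r=o(\log d)$. For all sufficiently large $d$ we therefore have
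\begin{equation}\label{eq:par}
k\leq2\sqrt d,\qquad \log_2m\leq4^r,\qquad 2^{6\cdot3^r}\leq m.
\end{equation}
We assume these inequalities from now on. Set $I=[k]\times[m]$. We think of $\R^I$ as the space of matrices with $k$ \emph{rows} and $m$ \emph{columns}.

\begin{Definition}
A vector in $\R^I$ is \emph{dense} if it is nonzero and each of its nonzero rows has at least $m/2$ nonzero entries.
\end{Definition}

\begin{Lemma}\label{lem:dense}
There is a subspace $L\subset\R^I$ of dimension $d+1$ all of whose nonzero vectors are dense.
\end{Lemma}

\begin{proof}
Let $L_0\subset\R^m$ consist of the vectors $(f(1),\ldots,f(m))$, where $f$ is a real polynomial of degree less than $k$. This space has dimension $k$, and each of its nonzero vectors has at most $k-1<m/2$ zero entries. The matrices with all rows in $L_0$ form a space of dimension $k^2\geq d+1$. Any $(d+1)$-dimensional subspace of it will do.
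\end{proof}

\subsection{Labellings}

For $1\leq j\leq r$ put
$$\Delta_j=2^{6\cdot3^j},\qquad a_j=\lceil m/\Delta_j\rceil,\qquad D_j=16\Delta_j.$$
By \eqref{eq:par} we have $\Delta_j\leq m$. Consequently
\begin{equation}\label{eq:aj}
a_j\leq\frac{2m}{\Delta_j}\leq\frac m2,\qquad a_jD_j\geq16m,\qquad 4D_j\leq2^{8\cdot3^j}.
\end{equation}

\begin{Lemma}\label{lem:disp}
For $1\leq j\leq r$ there are nonempty sets $N_j(c)\subset[m]$, $c\in[m]$, of cardinality at most $D_j$, with the following property. If $U\subset[m]$ and $\#U\geq a_j$, then $N_j(c)\cap U=\emptyset$ for at most $m/8$ columns $c$.
\end{Lemma}

\begin{proof}
Let each $N_j(c)$ consist of $D_j$ uniformly random columns, with all choices independent and repetitions allowed. Fix $U,W\subset[m]$ with $\#U\geq a_j$ and $\#W>m/8$. The probability that $N_j(c)$ misses $U$ for all $c\in W$ is at most
$$(1-a_j/m)^{D_jm/8}\leq\exp(-a_jD_j/8)\leq\exp(-2m).$$
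There are at most $4^m$ pairs $(U,W)$, and $4^m\exp(-2m)<1$.
\end{proof}

We fix such sets. For $0\leq j\leq r$ divide $[k]$ into consecutive intervals of length $4^j$, the \emph{blocks of level} $j$. A block of level $j\geq1$ is the union of four blocks of level $j-1$, its \emph{children}. The blocks of level $r$ are called \emph{top blocks}.

\begin{Definition}
A \emph{labelling} $\lambda$ of a block $B$ assigns a column $\lambda(B')\in[m]$ to every block $B'\subset B$, subject to the following rule: if $B'$ has level $j\geq1$ and $B''$ is a child of $B'$, then
$$\lambda(B'')\in N_j(\lambda(B')).$$
We call $\lambda(B)$ the \emph{root label} of $\lambda$. The \emph{trace} of $\lambda$ is the set
$$T(\lambda)=\{(y,\lambda(\{y\})):y\in B\}\subset I.$$
The \emph{shadow} $\Sh(B,c)$ is the union of the traces of all labellings of $B$ with root label $c$.
\end{Definition}

\begin{Lemma}\label{lem:count}
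Let $B$ be a block of level $j$ and let $c\in[m]$. The number of labellings of $B$ with root label $c$ is at least $1$ and at most $2^{96\cdot4^j}$. Moreover $\#\Sh(B,c)\leq2^{4\cdot3^{j+1}}$.
\end{Lemma}

\begin{proof}
We choose the labels from the top down. For $1\leq h\leq j$ the block $B$ contains $4^{j-h+1}$ blocks of level $h-1$. For each of them there are between $1$ and $D_h$ choices. By \eqref{eq:aj}, the binary logarithm of the number of labellings is at most
$$\sum_{h=1}^j8\cdot3^h\cdot4^{j-h+1}\leq32\cdot4^j\sum_{h\geq1}(3/4)^h=96\cdot4^j.$$
An element of the shadow is reached by descending $j$ times to a child and choosing an admissible label for it. Hence
$$\#\Sh(B,c)\leq\prod_{h=1}^j4D_h\leq2^{8(3+\cdots+3^j)}\leq2^{4\cdot3^{j+1}}.$$
\end{proof}

Let $t\in\R^I_{\geq0}$. The \emph{weight} of a labelling $\lambda$ is $\la\one_{T(\lambda)},t\ra$. We write $F_B(c)$ for the largest weight of a labelling of $B$ with root label $c$, suppressing the dependence on $t$. Once the root label is fixed, the children of a block can be labelled independently. Thus $F_{\{y\}}(c)=t_{(y,c)}$, and for a block $B$ of level $j\geq1$ we have
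\begin{equation}\label{eq:rec}
F_B(c)=\sum_{B'\text{ child of }B}\ \max_{c'\in N_j(c)}F_{B'}(c').
\end{equation}

\section{Proof of the main result}

Let $z\in[k]$ be a row and let
$$\{z\}=A_0\subset A_1\subset\cdots\subset A_r$$
be the blocks containing it. For $1\leq j\leq r$ we call the three children of $A_j$ other than $A_{j-1}$ the \emph{companions of $z$ of order} $j$. They have level $j-1$. The top block $A_r$ is the disjoint union of $\{z\}$ and the companions of $z$.

\begin{Definition}
A \emph{record} $\omega$ consists of the following data:
\begin{enumerate}[(a)]
\item a row $z$;
\item for $1\leq j\leq r$ and every companion $B$ of $z$ of order $j$, a set $U_B$ of $a_j$ columns, and for every $c\in U_B$ a labelling $\lambda_{B,c}$ of $B$ with root label $c$;
\item a labelling of every top block.
\end{enumerate}
We denote the collection in (c) by $\lambda$, and the union of its traces by $T(\lambda)$. The \emph{support} of the record is
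$$S(\omega)=(\{z\}\times[m])\ \cup\ \bigcup_B\bigcup_{c\in U_B}\Sh(B,c)\ \cup\ T(\lambda),$$
where $B$ runs through the companions of $z$.
\end{Definition}

\begin{Lemma}\label{lem:records}
There are at most $2^{100k}$ records, and $\#S(\omega)\leq5k$ for each of them.
\end{Lemma}

\begin{proof}
There are $k\leq2^k$ choices in (a).

Let $B$ be a companion of order $j$. We have $\binom m{a_j}\leq(em/a_j)^{a_j}\leq(4\Delta_j)^{a_j}$. By Lemma \ref{lem:count}, the binary logarithm of the number of choices for $U_B$ and the labellings $\lambda_{B,c}$ is therefore at most
$$a_j\,(2+6\cdot3^j+96\cdot4^{j-1})\leq30\cdot4^ja_j.$$
By \eqref{eq:aj}, the sum of these numbers over all companions is at most
$$180\,m\sum_{j\geq1}4^j\,2^{-6\cdot3^j}\leq m.$$
So there are at most $2^{2k}$ choices in (b).

By Lemma \ref{lem:count} and \eqref{eq:par}, a top block has at most $m\,2^{96\cdot4^r}\leq2^{97\cdot4^r}$ labellings. There are $k/4^r$ top blocks, which gives at most $2^{97k}$ choices in (c). This proves the first claim.

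By Lemma \ref{lem:count} and \eqref{eq:aj}, the shadows in $S(\omega)$ have altogether at most
$$\sum_{j=1}^r3a_j\,2^{4\cdot3^j}\leq6m\sum_{j\geq1}2^{-2\cdot3^j}\leq m$$
elements. Hence $\#S(\omega)\leq m+m+k=5k$.
\end{proof}

\begin{Definition}\label{def:opt}
A record is \emph{optimal for} $t\in\R^I_{\geq0}$ if:
\begin{enumerate}[(a)]
\item the sum of the entries of $t$ in row $z$ is the largest row sum of $t$;
\item for every companion $B$ of $z$, we have $F_B(c)\geq F_B(c')$ whenever $c\in U_B$ and $c'\notin U_B$, and every $\lambda_{B,c}$ has weight $F_B(c)$;
\item on every top block, $\lambda$ has the largest weight among all labellings of that block.
\end{enumerate}
\end{Definition}

Ties may be broken arbitrarily, so a given $t$ can have many optimal records. The next proposition shows that any two of them overlap.

\begin{Proposition}\label{prop:meet}
Let $t\in\R^I_{\geq0}$ be dense, and let $\omega$ and $\omega'$ be records that are optimal for $t$. Then
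$$S(\omega)\cap S(\omega')\cap\supp t\neq\emptyset.$$
\end{Proposition}

\begin{proof}
From $\omega$ we use the row $z$, the blocks $A_j$ containing it, and the sets $U_B$. From $\omega'$ we only use the labelling of the top block $A_r$, which we denote by $\lambda'$.

For a companion $B$ of $z$ put
$$v_B=\min_{c\in U_B}F_B(c)\geq0.$$
By optimality of $\omega$,
\begin{equation}\label{eq:quant}
F_B(c)>v_B\quad\Longrightarrow\quad c\in U_B.
\end{equation}
Let $V_j$ be the sum of the numbers $v_B$ over all companions of order at most $j$, so that $V_0=0$. Define
$$G_j=\{c\in[m]:F_{A_j}(c)>V_j\}.$$

We claim that $\#G_j\geq m/2$ for $0\leq j\leq r$. Row $z$ of $t$ is nonzero, because it has the largest sum and $t\neq0$. The set $G_0$ is the support of this row, so the claim for $j=0$ follows from the density of $t$.

Suppose that $\#G_{j-1}\geq m/2$. By \eqref{eq:aj} we then have $\#G_{j-1}\geq a_j$. Apply Lemma \ref{lem:disp} to $G_{j-1}$ and to the three sets $U_B$ belonging to the companions of order $j$. We find at least $m-4\cdot m/8=m/2$ columns $c$ for which $N_j(c)$ meets all four sets. For such a column, the summand of $A_{j-1}$ in the formula \eqref{eq:rec} for $F_{A_j}(c)$ is greater than $V_{j-1}$. The summand of each companion $B$ is at least $v_B$. Hence $c\in G_j$, and the claim follows.

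In particular $G_r\neq\emptyset$. Since $\lambda'$ is a labelling of $A_r$ of largest weight, its weight is greater than $V_r$. This weight is the sum of the entry $t_{(z,\lambda'(\{z\}))}$ and the weights of the restrictions of $\lambda'$ to the companions of $z$. So at least one of the following two cases occurs.

In the first case $t_{(z,\lambda'(\{z\}))}>0$. The position $(z,\lambda'(\{z\}))$ lies in row $z$ and in the trace of $\lambda'$, so it belongs to both $S(\omega)$ and $S(\omega')$.

In the second case there is a companion $B$ such that the restriction $\lambda'|_B$ has weight greater than $v_B$. Then $F_B(\lambda'(B))>v_B$, and \eqref{eq:quant} gives $\lambda'(B)\in U_B$. Therefore
$$T(\lambda'|_B)\subset\Sh(B,\lambda'(B))\subset S(\omega).$$
The trace $T(\lambda'|_B)$ is also contained in $S(\omega')$. It meets $\supp t$, since its weight is greater than $v_B\geq0$.
\end{proof}

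To apply Proposition \ref{prop:double} we need to express optimality by a single linear maximization, and to discard the coordinates at which $t$ vanishes. A perturbation achieves both.

\begin{Proposition}\label{prop:family}
Let $K\subset\R^I_{\geq0}$ be a compact set of dense vectors. There is a finite set $\U\subset\R^I_{\geq0}$ which is intersecting over $K$ and satisfies
$$\sum_{u\in\U}b^{\#\supp u}\leq2^{100k}(1+b)^{5k}\qquad\text{for all }b\geq1.$$
\end{Proposition}

\begin{proof}
To a record $\omega$ we associate the vectors
$$u_1(\omega)=\one_{\{z\}\times[m]}+\one_{T(\lambda)},\qquad u_2(\omega)=\sum_B\sum_{c\in U_B}\one_{T(\lambda_{B,c})},\qquad u_3(\omega)=\one_{S(\omega)}.$$
By Definition \ref{def:opt}, the record $\omega$ is optimal for $t$ if and only if it maximizes $\la u_1,t\ra$ among all records, and maximizes $\la u_2,t\ra$ among the records with the same $z$ and $\lambda$.

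Let $\e>0$ satisfy $5k\e^3<1$, and put
$$u^\e(\omega)=u_1(\omega)+\e\,u_2(\omega)+\e^2u_3(\omega).$$
This vector has support $S(\omega)$, and all its entries there are at least $\e^2$. For $A\subset S(\omega)$ let $u^\e(\omega)|_A$ be the vector obtained by setting the entries outside $A$ to zero. Define
$$\U_\e=\big\{(1-\e^3\#A)\,u^\e(\omega)|_A\ :\ \omega\text{ a record},\ A\subset S(\omega)\big\}.$$
The element given by the pair $(\omega,A)$ has support $A$. Since $\sum_{A\subset S(\omega)}b^{\#A}=(1+b)^{\#S(\omega)}$, Lemma \ref{lem:records} gives the required estimate for every $\U_\e$. We show that $\U_\e$ is intersecting over $K$ for some $\e$.

Let $(\omega,A)$ give an element that is maximal at $t\in K$. Its scalar product with $t$ is positive, as we see by comparing with a record whose row $z$ is a nonzero row of $t$. If $t_i=0$ for some $i\in A$, then deleting $i$ from $A$ increases the factor $1-\e^3\#A$ and does not change $\la u^\e(\omega)|_A,t\ra$. This contradicts maximality. So condition (i) of Definition \ref{def:int} holds for every $\e$.

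Next compare $(\omega,A)$ with $(\eta,S(\eta))$ for an arbitrary record $\eta$. The numbers $\la u^\e(\eta),t\ra$ are bounded independently of $\e$, $\eta$ and $t\in K$. Hence there is a constant $C_0$, independent of these, such that
\begin{equation}\label{eq:approx}
\la u^\e(\omega),t\ra\geq\la u^\e(\omega)|_A,t\ra\geq(1-5k\e^3)\la u^\e(\eta),t\ra\geq\la u^\e(\eta),t\ra-C_0\e^3.
\end{equation}
Taking $\eta=\omega$ we get
\begin{equation}\label{eq:small}
t_i\leq C_0\e\qquad\text{for all }i\in S(\omega)\setminus A.
\end{equation}

Assume that condition (ii) fails for every $\e$. Then there are $\e_\nu\to0$, vectors $t_\nu\in K$, and two pairs with disjoint sets $A$ and $A'$ whose elements of $\U_{\e_\nu}$ are maximal at $t_\nu$. After passing to a subsequence, the pairs $(\omega,A)$ and $(\omega',A')$ do not depend on $\nu$, and $t_\nu$ converges to some $t\in K$.

Passing to the limit in \eqref{eq:approx} shows that $\la u_1(\omega),t\ra\geq\la u_1(\eta),t\ra$ for all $\eta$. If $\eta$ has the same $z$ and $\lambda$ as $\omega$, then the terms $u_1$ cancel in \eqref{eq:approx}. Dividing by $\e_\nu$ and passing to the limit gives $\la u_2(\omega),t\ra\geq\la u_2(\eta),t\ra$. Thus $\omega$ is optimal for $t$, and in the same way so is $\omega'$.

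Since $t\in K$ is dense, Proposition \ref{prop:meet} provides $i\in S(\omega)\cap S(\omega')$ with $t_i>0$. By \eqref{eq:small}, applied to $t_\nu$ for large $\nu$, this position lies in both $A$ and $A'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finitely many dimensions can be absorbed in the constant $C$, so we may assume \eqref{eq:par}. Let $L$ be the subspace from Lemma \ref{lem:dense}. The set $K=\{|x|:x\in S(L)\}$ is compact and consists of dense vectors. Let $\U$ be the set given by Proposition \ref{prop:family}. By Proposition \ref{prop:double},
$$\mu(\RP^d)\leq\frac12\sum_{u\in\U}2^{\#\supp u}\leq2^{100k}\,3^{5k}\leq2^{108k}\leq2^{216\sqrt d}.$$
\end{proof}

\begin{Remark}
We have not tried to optimize the constants. We do not know whether the quotient $d^{-1/2}\log\mu(\RP^d)$ converges.
\end{Remark}

\section{Spherical space forms}

The group $\{\pm1\}$ entered the argument only through Proposition \ref{prop:double}. To prove Theorem \ref{thm:forms} we keep Proposition \ref{prop:family} as it is and generalize the folding map and the double.

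Let $\Gamma$ be a finite group that acts freely and orthogonally on some sphere. Let $E$ be the orthogonal sum of one copy of each irreducible real representation of $\Gamma$ on whose unit sphere $\Gamma$ acts freely. Then $\Gamma$ acts freely on $S(E)$. Choose $0<\alpha<\pi/2$ such that
\begin{equation}\label{eq:angle}
\angle(\xi,\gamma\xi)>4\alpha\qquad\text{for all }\xi\in S(E)\text{ and }\gamma\neq1.
\end{equation}
Choose also a finite $\Gamma$-invariant set $Z\subset S(E)$ such that every point of $S(E)$ is within angle $\alpha$ of $Z$. These choices depend only on $\Gamma$.

\begin{Definition}
For $x\in E^I$ define $|x|_Z\in\R^I_{\geq0}$ by $(|x|_Z)_i=\max_{\xi\in Z}\la\xi,x_i\ra$. For a finite set $\U\subset\R^I_{\geq0}$ let
$$D_Z\U=\{(u_i\xi_i)_{i\in I}\ :\ u\in\U,\ \xi_i\in Z\}\subset E^I.$$
\end{Definition}

The map $x\mapsto|x|_Z$ is continuous. Since $\alpha<\pi/2$, it preserves supports. The set $D_Z\U$ is invariant under the diagonal action of $\Gamma$ and has at most $\sum_{u\in\U}(\#Z)^{\#\supp u}$ elements. For $E=\R$ and $Z=\{\pm1\}$ we recover the notions of Section 2.2.

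\begin{Proposition}\label{prop:double2}
Let $V\subset E^I$ be a nonzero subrepresentation. If $\U$ is intersecting over $\{|x|_Z:x\in S(V)\}$, then $\mu(S(V)/\Gamma)\leq\#D_Z\U$.
\end{Proposition}

\begin{proof}
Let $P$ be the convex hull of the orthogonal projection of $D_Z\U$ to $V$. It is $\Gamma$-invariant. For $x\in S(V)$ and $w=(u_i\xi_i)\in D_Z\U$ we have
$$\la w,x\ra\leq\la u,|x|_Z\ra,$$
with equality if and only if $\xi_i$ maximizes $\la\cdot,x_i\ra$ on $Z$ for every $i\in\supp u$. As in Proposition \ref{prop:double}, it follows that $0$ is an interior point of $P$.

The group $\Gamma$ acts freely on the vertices of $P$. So we can choose, for each vertex $p$, a preimage $w(p)\in D_Z\U$ such that $w(\gamma p)=\gamma w(p)$ for all $\gamma\in\Gamma$.

Let $p$ and $q$ be neighbours, both maximizing $\la\cdot,x\ra$ on $P$ with $x\in S(V)$. The elements of $\U$ underlying $w(p)$ and $w(q)$ are maximal at $|x|_Z$. By Definition \ref{def:int}, their supports meet and are contained in $\supp x$. Every nonzero entry $w(p)_i$ or $w(q)_i$ points towards an element of $Z$ closest to the direction of $x_i$. Hence
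\begin{equation}\label{eq:close}
\angle(w(p)_i,w(q)_i)\leq2\alpha\qquad\text{for all }i\in\supp w(p)\cap\supp w(q)\neq\emptyset.
\end{equation}

Suppose that $p$ is a neighbour of both $q$ and $\gamma q$. The vectors $w(q)$ and $w(\gamma q)$ have the same support. Applying \eqref{eq:close} twice at one position $i$ of the common support gives $\angle(w(q)_i,\gamma w(q)_i)\leq4\alpha$. By \eqref{eq:angle} we have $\gamma=1$. Now Lemma \ref{lem:quot} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
In each dimension $\Gamma$ has only finitely many representations up to isomorphism. We may therefore assume that $d$ is large enough for \eqref{eq:par}.

The representation $\R^{d+1}$ is a sum of at most $d+1$ irreducible representations, each of which occurs in $E$. With $L$ as in Lemma \ref{lem:dense}, it is thus isomorphic to a subrepresentation
$$V\subset L\otimes E\subset\R^I\otimes E=E^I,$$
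and $S^d/\Gamma$ is homeomorphic to $S(V)/\Gamma$.

Let $x\in S(V)$ and consider a nonzero row of $x$. Choose a linear form on $E$ that does not vanish on one of the entries of this row. Applying it to all entries of $x$ produces a vector of $L$ in which the same row is nonzero. Hence the row has at least $m/2$ nonzero entries. So the compact set $K=\{|x|_Z:x\in S(V)\}$ consists of dense vectors. Propositions \ref{prop:family} and \ref{prop:double2} give
$$\mu(S^d/\Gamma)\leq2^{100k}(1+\#Z)^{5k}.$$
Since $k\leq2\sqrt d$, this proves the upper bound.

If $\Gamma$ has even order, it contains an involution. An orthogonal involution without fixed points on $S^d$ is the antipodal map. Hence $\RP^d$ is a covering space of $S^d/\Gamma$ of degree $\#\Gamma/2$. A triangulation of $S^d/\Gamma$ lifts to one of $\RP^d$ with $\#\Gamma/2$ times as many vertices, and the lower bound follows from Theorem \ref{thm:lower}.
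\end{proof}

\end{document}
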